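\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbD}{\mathbb{D}}
\newcommand{\area}{\mathrm{Area}}
\newcommand{\diff}{\mathrm{diff}}
\newcommand{\Id}{\mathrm{Id}}
\DeclareMathOperator{\rot}{rot}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\re}{Re}

\newtheorem{theo}{Theorem}
\newtheorem*{smoothing}{Smoothing theorem}
\newtheorem{lemm}{Lemma}[section]
\newtheorem{prop}[lemm]{Proposition}
\newtheorem{coro}[lemm]{Corollary}

\title{Simplicity and fragmentation of area-preserving maps:\\
a short proof by a Hermitian form}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In 2009, Le Roux proved that the group of compactly supported area-preserving
homeomorphisms of the open disc is simple if and only if the area-preserving
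diffeomorphisms of the plane have a bounded fragmentation property. We give a
short proof of this theorem by showing directly that both conditions fail. In
particular we recover the non-simplicity theorem of Cristofaro-Gardiner,
Humili\`ere and Seyfaddini without Floer homology. The main step is an
integration by parts, which shows that a Hermitian form preserved by
area-preserving diffeomorphisms has finitely many positive directions.
\end{abstract}

\textbf{AMS classification:} 37E30, 57S05, 53D50.

\textbf{Keywords:} area-preserving homeomorphism; fragmentation norm; simple
group; quasi-morphism; Hermitian form.

\bigskip
\bigskip

Let $\bbD^2$ be the closed euclidean disc of area $1$ centred at the origin, and let
$$
G=\mathrm{Homeo}(\bbD^2,\partial\bbD^2,\area)
$$
consist of its area-preserving homeomorphisms with support in the interior.
Fathi~\cite{Fathi} asked whether $G$ is simple. Le Roux~\cite{LeRoux} turned this
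into a question about fragmentation: can all the maps supported in a disc be cut
into a bounded number of maps supported in discs of half the area? He denoted
this property by $(P_0)$ in the plane, and by $(P_\rho)$ for discs of area $\rho$
inside $\bbD^2$. Both have smooth versions. He also introduced a family of normal
subgroups $N_\varphi$ of $G$; all the definitions are recalled in
section~\ref{sec.def}. The following statement gathers Theorems 1, 2, 3 and
Lemma~4.1 of~\cite{LeRoux}.

\begin{theo}[Le Roux]\label{theo.main}
The following six assertions are equivalent.
\begin{enumerate}
\item $G$ is simple.
\item $N_\varphi=G$ for some $\varphi$.
\item $(P_\rho)$ holds for some $\rho\in(0,1]$.
\item $(P^\diff_\rho)$ holds for some $\rho\in(0,1]$.
\item $(P_0)$ holds.
\item $(P^\diff_0)$ holds.
\end{enumerate}
Moreover, $(P_\rho)$ is equivalent to $(P_\rho^\diff)$ for each $\rho\in(0,1]$.
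\end{theo}

The original proof passes from one assertion to another without deciding any of
them. Later, Cristofaro-Gardiner, Humili\`ere and Seyfaddini~\cite{CGHS} used
periodic Floer homology to prove that $G$ is not simple, and deduced from
Theorem~\ref{theo.main} that the properties $(P_\rho)$ fail. Other
Floer-theoretic proofs of non-simplicity are given in~\cite{PS,CGHMSS}. The point
of this paper is that one can disprove all the assertions by hand, and that this
is quicker than comparing them. Everything follows from one statement.

\begin{theo}\label{theo.fail}
Let $D$ be an open euclidean disc, let $0<\alpha<\area(D)$, and let $m\geq1$.
Some area-preserving diffeomorphism with compact support in $D$ is not a product
of $m$ area-preserving homeomorphisms of the plane, each supported in a
topological disc of area less than $\alpha$.
\end{theo}

Here the map is smooth, while the factors are only continuous and may be
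supported anywhere in the plane. So all the fragmentation properties are treated
at once. The statement could be deduced from~\cite{CGHS} and~\cite{LeRoux}; what
is new is the proof. We let diffeomorphisms act on the solutions of
$d\eta=i\lambda\wedge\eta$, where $\lambda$ is a primitive of the area form. This
action preserves the Hermitian form $i\int\eta\wedge\bar\eta$. The form has no
positive direction on a disc of area $2\pi$, and exactly $n-1$ on a disc of area
$2\pi n$. The positive directions give a rotation number, which is bounded on
maps with small support and unbounded on twists.

Apart from textbook material, we quote only the density of diffeomorphisms among
area-preserving homeomorphisms, which~\cite{LeRoux} also uses for the smooth
assertions. We do not need the other ingredients of that paper: Fathi's
fragmentation lemma, the infinite products of commutators, Thurston's trick, the
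uniform fragmentation near the identity, and the theorems of Sch\"onflies,
Oxtoby--Ulam, Smale and Moser.

Several ideas are borrowed. Section~\ref{sec.simple} is Le Roux's diagonal
argument. Step~2 of section~\ref{sec.fail} is Bonatti's idea of shrinking the
complement of the supports \cite[section~1]{LeRoux}, carried out here with
Knothe's triangular map~\cite{Knothe}. Quasi-morphisms from Floer theory were
used to disprove $(P_\rho)$ for $\rho>\frac12$ in~\cite{EPP} and
\cite[section~6]{LeRoux}, and Le Roux asked there for similar ones for all $\rho$.
Circles spaced by equal areas, as in section~\ref{sec.form}, appear
in~\cite{PS,CGHMSS}. Our action is that of prequantisation~\cite{Kostant}, applied
to $1$-forms. The Hermitian form is a continuous analogue of the invariant form
of the Burau representation~\cite{Squier,DM}. It was suggested by letting the
number of strands go to infinity in the constructions of Gambaudo and
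Ghys~\cite{GG04,GG05}. The rotation number is the classical one for the groups
$U(p,q)$ (see~\cite{GW}, and~\cite{BG} for the symplectic group). Finally, Jia and
Webb~\cite{JW} have used curve graphs, a different method that also avoids Floer
theory, to construct quasi-morphisms on the sphere vanishing on discs of a given
area.

Sections~\ref{sec.form} and~\ref{sec.rot} construct the Hermitian form and the
rotation number. Theorem~\ref{theo.fail} is proved in section~\ref{sec.fail}, and
Theorem~\ref{theo.main} in section~\ref{sec.simple}.

%%%%%%%%%%%%%%%%%%%%%%%%
\section{Norms and fragmentation properties}\label{sec.def}

Let $H$ be the group of compactly supported area-preserving homeomorphisms of
$\bbR^2$, and $H(U)$ the subgroup of elements supported in an open set $U$. Thus
$G=H(\mathrm{Int}\,\bbD^2)$. The superscript ``diff'' denotes the subgroup of
$C^\infty$-diffeomorphisms. The result we quote is the following. It is due to
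Oh~\cite{Oh} and Sikorav~\cite{Sikorav}, building on Munkres~\cite{Munkres}; see
also \cite[sections~1 and~5]{Muller}.

\begin{smoothing}
For every open euclidean disc $D$, each element of $H(D)$ is a uniform limit of
elements of $H^\diff(D)$.
\end{smoothing}

The next definitions come from~\cite{LeRoux}. In either of the groups $G$ and $H$,
a \emph{topological disc} is the image of a closed euclidean disc by an element
of the group. The \emph{size} of an element is the infimum of the areas of the
topological discs containing its support. For $\rho\in(0,1]$, the fragmentation
properties read as follows.
\begin{itemize}
\item[$(P_\rho)$] For some $\rho'\in(0,\rho)$ and some $m$, all elements of $G$ of
size $<\rho$ are products of $m$ elements of $G$ of size $<\rho'$.
\item[$(P_0)$] For some $m$, all elements of $H$ of size $<1$ are products of $m$
elements of $H$ of size $<\frac12$.
\end{itemize}
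Factors equal to the identity are allowed. Replacing $G$ and $H$ by $G^\diff$ and
$H^\diff$ gives $(P_\rho^\diff)$ and $(P_0^\diff)$.

For $g\in G$, let $\|g\|_\rho$ be the word length of $g$ with respect to the
elements of $G$ of size $<\rho$. We allow the value $\infty$, so that we need not
know that these elements generate $G$. This length is subadditive, invariant under
inversion and conjugation, and non-increasing in $\rho$. Hence every
non-increasing function $\varphi:(0,1]\to\bbR^+$ defines a normal subgroup
$$
N_\varphi=\{g\in G:\ \|g\|_\rho=O(\varphi(\rho))\text{ as }\rho\to0\}.
$$

%%%%%%%%%%%%%%%%%%%%%%%%
\section{The Hermitian form}\label{sec.form}

We use the coordinate $s=\frac12(x^2+y^2)$ and the polar angle $\theta$. The disc
$B_c=\{s<c\}$ has area $2\pi c$. The form
$\lambda=s\,d\theta=\frac12(x\,dy-y\,dx)$ satisfies
$d\lambda=ds\wedge d\theta=dx\wedge dy$.

For an open set $U\subset\bbR^2$, let $V(U)$ be the space of smooth complex
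$1$-forms $\eta$ with compact support in $U$ such that
$$
d\eta=i\lambda\wedge\eta .
$$
It carries the Hermitian form
$$
\langle\eta,\xi\rangle=\frac{i}{2\pi}\int\eta\wedge\bar\xi,
\qquad Q(\eta)=\langle\eta,\eta\rangle .
$$
For $s>0$, expand $\eta$ in a Fourier series,
$$
\eta=\sum_{k\in\bbZ}e^{ik\theta}\big(a_k(s)\,ds+b_k(s)\,d\theta\big).
$$
The equation $d\eta=i\lambda\wedge\eta$ becomes
\begin{equation}\label{eq.ode}
b_k'=i(k-s)\,a_k ,
\end{equation}
and Parseval's formula gives
\begin{equation}\label{eq.Q}
Q(\eta)=\sum_{k}\int_0^\infty 2\re\big(ia_k\bar b_k\big)\,ds
=\sum_{k}\int_0^\infty\frac{(|b_k|^2)'}{k-s}\,ds .
\end{equation}
Sum and integral may be exchanged: the euclidean lengths of $\partial_s$ and
$\partial_\theta$ have product $1$, so $\sum_k|a_kb_k|\leq\sup|\eta|^2$.

\begin{lemm}\label{lem.key}
Let $n\geq1$ be an integer and $\eta\in V(B_n)$. If $b_k(k)=0$ for
$k=1,\dots,n-1$, then $Q(\eta)\leq0$. In particular $Q\leq0$ on $V(B_1)$.
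\end{lemm}

\begin{proof}
We also have $b_k(k)=0$ for $k\geq n$, because of the support of $\eta$. So for
every $k\in\bbZ$ the function $|b_k|^2/(k-s)$ is smooth on $(0,\infty)$. It
vanishes for large $s$. It tends to $0$ as $s\to0$: for $k\neq0$ because
$b_k=O(\sqrt s)$, and for $k=0$ because Stokes' formula gives
$2\pi b_0(s)=\int_{B_s}d\eta=O(s)$. Integrating~\eqref{eq.Q} by parts, we get
$$
Q(\eta)=-\sum_k\int_0^\infty\frac{|b_k|^2}{(k-s)^2}\,ds\leq0,
$$
as claimed.
\end{proof}

\subsection*{Positive directions}

Fix $\delta\in(0,\frac14]$. Choose a smooth even function $\beta:\bbR\to[0,1]$
that is supported in $[-\delta,\delta]$, equal to $1$ near $0$, and non-increasing
on $[0,\infty)$. For each integer $k\geq1$, set
$$
e_k=e^{ik\theta}\Big(i\,\frac{\beta'(s-k)}{s-k}\,ds+\beta(s-k)\,d\theta\Big).
$$
These forms are smooth and satisfy~\eqref{eq.ode}. They are supported in the
disjoint annuli $\{|s-k|\leq\delta\}$.

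\begin{coro}\label{cor.split}
Let $E\subset V(B_n)$ be the span of $e_1,\dots,e_{n-1}$. Then $Q$ is positive
definite on $E$, so that $V(B_n)=E\oplus E^\perp$, and $Q\leq0$ on $E^\perp$.
\end{coro}

\begin{proof}
The $e_k$ are orthogonal, and $Q(e_k)=-\int(\beta^2)'(u)\,\frac{du}{u}>0$
by~\eqref{eq.Q}. If some $\xi\in E^\perp$ had $Q(\xi)>0$, then $Q$ would be
positive definite on the $n$-dimensional space $E\oplus\bbC\xi$. But this space
contains a non-zero solution of the $n-1$ linear conditions of
Lemma~\ref{lem.key}.
\end{proof}

\subsection*{Invariance}

Let $U\subset\bbR^2$ be an open set diffeomorphic to a disc, and let
$\psi:U\to\bbR^2$ be a smooth embedding preserving $dx\wedge dy$. Then
$\psi^*\lambda-\lambda=dF$ for some real function $F$ on $U$. For
$\eta\in V(\psi(U))$ we have
$$
d\big(e^{-iF}\psi^*\eta\big)=i(\psi^*\lambda-dF)\wedge e^{-iF}\psi^*\eta
=i\lambda\wedge e^{-iF}\psi^*\eta .
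$$
Thus $\eta\mapsto e^{-iF}\psi^*\eta$ is an isomorphism from $V(\psi(U))$ to
$V(U)$. By change of variables, it preserves the Hermitian form.

We call $U$ \emph{small} if it is diffeomorphic to a disc and admits such an
embedding into $B_1$. Lemma~\ref{lem.key} yields the following.

\begin{coro}\label{cor.small}
If $U$ is small, then $Q\leq0$ on $V(U)$.
\end{coro}

For $g\in H^\diff$, let $F_g$ be the primitive of $g^*\lambda-\lambda$ that
vanishes near infinity, and put
$$
T_g\eta=e^{-iF_g}g^*\eta .
$$
This is an isometry of $V(\bbR^2)$. Since $F_{gh}=F_g\circ h+F_h$, we have
$T_{gh}=T_hT_g$. If $g$ is supported in an open set $U$ diffeomorphic to a disc,
then
\begin{equation}\label{eq.local}
T_g\eta-\eta\in V(U)\quad\text{for every }\eta\in V(\bbR^2).
\end{equation}
Indeed, $\supp g$ lies in a smooth closed disc $K\subset U$. On the connected set
$\bbR^2\setminus K$ we have $g=\Id$ and $dF_g=0$, hence $F_g=0$.

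%%%%%%%%%%%%%%%%%%%%%%%%
\section{The rotation number}\label{sec.rot}

Choose a smooth function $\kappa$ equal to $1$ on $[0,1+\delta]$ and to $0$ on
$[1+2\delta,\infty)$. For $\tau\in\bbR$, define the \emph{twist}
$\Phi_\tau\in H^\diff(B_2)$ by
$$
\Phi_\tau(s,\theta)=(s,\theta+\tau\kappa'(s)).
$$

\begin{prop}\label{prop.rot}
Let $n\geq2$ be an integer and $\Delta=n\pi/2$. There are a function
$\rot:H^\diff(B_n)\to\bbR$ and a number $\varepsilon>0$ such that
\begin{enumerate}
\item $|\rot(gh)-\rot(g)-\rot(h)|\leq\Delta$ for all $g,h$;
\item $\rot(\Phi_\tau)=\tau$ for all $\tau$;
\item $|\rot(g)|\leq\Delta$ if $g$ is supported in a small open set;
\item $|\rot(g)|\leq3\Delta$ if $g$ is supported in $B_{n/9}$ and moves every
point by less than $\varepsilon$.
\end{enumerate}
\end{prop}

We view the space $E$ of Corollary~\ref{cor.split} as a Hilbert space of
dimension $n-1$, with $|v|^2=Q(v)$. For $g\in H^\diff(B_n)$ and $v\in E$, let
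$A(g)v$ be the orthogonal projection of $T_gv$ to $E$.

\begin{lemm}\label{lem.block}
The endomorphisms $A(g)$ are invertible. For all $g,h$ we have
$$
A(gh)=A(h)(I+Z)A(g)\quad\text{with }\|Z\|<1 .
$$
\end{lemm}

\begin{proof}
Let $v,w\in E$ be non-zero. Since $T_h$ is an isometry, the projection of
$T_h^{-1}w$ to $E$ is $A(h)^*w$. Write
$$
T_gv=A(g)v+\xi,\qquad T_h^{-1}w=A(h)^*w+\zeta,\qquad \xi,\zeta\in E^\perp .
$$
The form $Q$ is positive on both left-hand sides, so
$$
0\leq-Q(\xi)<|A(g)v|^2,\qquad 0\leq-Q(\zeta)<|A(h)^*w|^2 .
$$
This gives invertibility, so the formula of the lemma defines $Z$. Next,
$$
\langle A(gh)v,w\rangle=\langle T_gv,T_h^{-1}w\rangle
=\langle A(g)v,A(h)^*w\rangle+\langle\xi,\zeta\rangle .
$$
The Cauchy--Schwarz inequality for $-Q$ on $E^\perp$ now gives
$$
|\langle ZA(g)v,A(h)^*w\rangle|=|\langle\xi,\zeta\rangle|<|A(g)v|\,|A(h)^*w| .
$$
As $A(g)v$ and $A(h)^*w$ are arbitrary non-zero vectors of the
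finite-dimensional space $E$, we conclude that $\|Z\|<1$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop.rot}]
For $t\in(0,1]$, consider Alexander's rescaling $g_t(z)=t\,g(z/t)$. It satisfies
$(gh)_t=g_th_t$ and $F_{g_t}(z)=t^2F_g(z/t)$. At $t_0=1/\sqrt{2n}$, both
$g_{t_0}$ and $F_{g_{t_0}}$ are supported in $B_{1/2}$, away from the $e_k$, so
$A(g_{t_0})=I$. We define $\rot(g)$ as the increment of a continuous argument of
$\det A(g_t)$ when $t$ goes from $t_0$ to $1$.

We will use the following observation.
\begin{itemize}
\item[$(*)$] Let $M_t$ be a continuous path of endomorphisms of $E$, starting at
$I$, whose eigenvalues always have positive real part. Then the increment of
$\arg\det M_t$ is at most $\Delta$ in absolute value.
\end{itemize}
Indeed, the sum of the arguments of the eigenvalues, each taken in
$(-\frac\pi2,\frac\pi2)$, is a continuous argument of the determinant.

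\medskip
\emph{Item 1.} Lemma~\ref{lem.block} gives $A((gh)_t)=A(h_t)(I+Z_t)A(g_t)$. Take
determinants and apply $(*)$ to $I+Z_t$.

\medskip
\emph{Item 2.} We have $\Phi_\tau^*\lambda-\lambda=\tau s\kappa''\,ds$, so
$F_{\Phi_\tau}=\tau(s\kappa'-\kappa)$. This equals $-\tau$ on the support of $e_1$
and $0$ on the supports of the other $e_k$, and $\Phi_\tau$ is the identity on all
these supports. Hence $T_{\Phi_\tau}$ multiplies $e_1$ by $e^{i\tau}$ and fixes
the other $e_k$. Therefore $\det A(\Phi_\tau)=e^{i\tau}$, and
$\rot(\Phi_\tau)-\tau\in2\pi\bbZ$. This difference is continuous in $\tau$,
because $\det A((\Phi_\tau)_t)$ is continuous in $(\tau,t)$ and never zero. It
vanishes at $\tau=0$, hence everywhere.

\medskip
\emph{Item 3.} For $v\in E$ we have
$$
Q(T_{g_t}v-v)=2|v|^2-2\re\langle A(g_t)v,v\rangle .
$$
If this is non-positive for every $v$, the eigenvalues of $A(g_t)$ have real part
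at least $1$. By $(*)$, we obtain $|\rot(g)|\leq\Delta$ as soon as
\begin{equation}\label{eq.crit}
Q(T_{g_t}v-v)\leq0\quad\text{for all }v\in E\text{ and }t\in(0,1].
\end{equation}
If $g$ is supported in a small set $U$, then $g_t$ is supported in $tU$, which is
also small. So~\eqref{eq.crit} follows from~\eqref{eq.local} and
Corollary~\ref{cor.small}.

\medskip
\emph{Item 4.} The half-annuli
$$
U_k=\{x>0,\ |s-k|<\tfrac12\},\qquad k=1,\dots,n-1,
$$
are disjoint. They are small, since $(s,\theta)\mapsto(2(s-k),\theta/2)$ sends
$U_k$ onto the rectangle $(-1,1)\times(-\frac\pi4,\frac\pi4)\subset B_1$. Choose
$\varepsilon$ so that, for each of these $k$, the closed
$\varepsilon$-neighbourhood of $\supp e_k$ lies in $\{|s-k|<\frac12\}$.

Suppose first that $f\in H^\diff(B_n)$ is supported in the half-plane $\{x>0\}$
and moves points by less than $\varepsilon$. The same holds for each $f_t$.
By~\eqref{eq.local} for the half-plane and the choice of $\varepsilon$, the form
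$T_{f_t}e_k-e_k$ belongs to $V(U_k)$. The spaces $V(U_k)$ are mutually orthogonal
and $Q\leq0$ on each of them. So $f$ satisfies~\eqref{eq.crit}, and
$|\rot(f)|\leq\Delta$.

Now let $g$ be as in item~4. If $R$ is the radius of $B_{n/9}$, then $B_n$ has
radius $3R$. Cutting off a linear Hamiltonian outside the disc of radius $2R$
gives some $h\in H^\diff(B_n)$ that coincides on $B_{n/9}$ with the translation
by $(R,0)$. The preceding paragraph applies to $f=hgh^{-1}$. Since $hg=fh$,
item~1 gives $|\rot(g)-\rot(f)|\leq2\Delta$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%
\section{Fragmentation fails}\label{sec.fail}

\begin{proof}[Proof of Theorem~\ref{theo.fail}]
After conjugating by a translation and a homothety, we may assume that
$\alpha=2\pi$ and $D=B_c$ with $c>1$. Take $\delta\in(0,\frac14]$ with
$1+2\delta<c$, so that the twists $\Phi_\tau$ are supported in $D$. We use
Proposition~\ref{prop.rot} with $n=9(m+3)$. Suppose that
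$$
\Phi_\tau=f_1\cdots f_m,
$$
where each $f_j\in H$ has size $<2\pi$. We will show that
$\tau\leq(2m+3)\Delta$. Any twist with a larger parameter then proves the theorem.

\medskip
\emph{Step 1: smoothing the discs.} For each $j$, some element of $H$ sends
$\supp f_j$ into an open euclidean disc of area $2\pi$. By the smoothing theorem,
so does some element of $H^\diff$. Hence $\supp f_j\subset\psi_j(B_1)$ for some
smooth embedding $\psi_j:\overline{B_1}\to\bbR^2$ preserving $dx\wedge dy$.

\medskip
\emph{Step 2: bringing the discs into $B_{m+3}$.} The compact set
$W=\overline{B_2}\cup\bigcup_j\psi_j(\overline{B_1})$ has area at most
$2\pi(m+2)$. Choose a smooth function $J>0$ on the plane, equal to $1$ on $W$,
whose integral is less than $2\pi(m+3)$. Let $\mu(s)$ be the mean value of
$\theta\mapsto J(s,\theta)$. In the coordinates $(s,\theta)$, set
$$
\Psi(s,\theta)=\Big(\int_0^s\mu(u)\,du,\ \
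\frac1{\mu(s)}\int_0^\theta J(s,u)\,du\Big).
$$
The first component increases with $s$, and for fixed $s$ the second is a
diffeomorphism of $\bbR/2\pi\bbZ$. The map $\Psi$ is the identity on $B_2$ and has
Jacobian $J$. So it is a smooth embedding of the plane into $B_{m+3}$, and it
preserves $dx\wedge dy$ on $W$.

Replace $\psi_j$ by $\Psi\psi_j$, and $f_j$ by $\Psi f_j\Psi^{-1}$ extended by the
identity. The product of the $f_j$ is still $\Phi_\tau$, because $\Phi_\tau$ is
supported in $B_2$. The new $f_j$ and $\psi_j$ still preserve area, and the small
sets $\psi_j(B_1)$ now lie in $B_{m+3}=B_{n/9}$.

\medskip
\emph{Step 3: smoothing the maps.} Apply the smoothing theorem to
$\psi_j^{-1}f_j\psi_j\in H(B_1)$. We obtain maps $f_j'\in H^\diff(\psi_j(B_1))$
as uniformly close to the $f_j$ as we wish. We choose them so that
$$
g=\Phi_\tau^{-1}f_1'\cdots f_m'\in H^\diff(B_{n/9})
$$
moves every point by less than $\varepsilon$. Items~1 and~3 of
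Proposition~\ref{prop.rot} give
$$
\rot(\Phi_\tau g)=\rot(f_1'\cdots f_m')\leq(2m-1)\Delta .
$$
Items~1, 2 and~4 then give
$$
\tau=\rot(\Phi_\tau)\leq\rot(\Phi_\tau g)+|\rot(g)|+\Delta\leq(2m+3)\Delta ,
$$
which is the announced bound.
\end{proof}

\begin{coro}\label{cor.fail}
For every $\rho\in[0,1]$, both $(P_\rho)$ and $(P_\rho^\diff)$ are false.
\end{coro}

\begin{proof}
For $\rho=0$, apply Theorem~\ref{theo.fail} with $\alpha=\frac12$ and
$\area(D)=\frac34$. For $0<\rho'<\rho\leq1$, apply it with $\alpha=\rho'$ and a
disc $D\subset\bbD^2$ whose area lies strictly between $\rho'$ and $\rho$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%
\section{Simplicity fails}\label{sec.simple}

We finish with the diagonal construction of \cite[section~2]{LeRoux}.

\begin{lemm}\label{lem.proper}
No subgroup $N_\varphi$ is equal to $G$, and $G$ is not simple.
\end{lemm}

\begin{proof}
Suppose that $N_\varphi=G$. Then every $\|g\|_\rho$ is finite for small $\rho$,
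hence for all $\rho$. Take a closed euclidean disc
$C\subset\bbD^2\setminus\{0\}$. For $j\geq1$, set $C_j=q^jC$ and
$\rho_j=\frac12\area(C_j)$. If $q>0$ is small enough, the $C_j$ are disjoint, and
$\bigcup_{l>j}C_l$ lies in a closed disc centred at $0$ of area $<\rho_j$. By
Theorem~\ref{theo.fail}, we can choose successively $g_j\in G$, supported in the
interior of $C_j$, with
$$
\|g_j\|_{\rho_j}>j\,\varphi(\rho_j)+\|g_1\cdots g_{j-1}\|_{\rho_j}+1 .
$$
Let $g$ be equal to $g_j$ on each $C_j$ and to the identity elsewhere. It belongs
to $G$, since the $C_j$ shrink to a point. For every $j$ we can write
$g=(g_1\cdots g_{j-1})\,g_j\,h_j$ with $h_j$ of size $<\rho_j$. So
$\|g\|_{\rho_j}>j\,\varphi(\rho_j)$. As $\rho_j\to0$, we get $g\notin N_\varphi$,
a contradiction.

Suppose now that $G$ is simple. For each $\rho$, the elements of size $<\rho$
generate a non-trivial normal subgroup, which must be $G$. So all the norms are
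finite. Pick $f\neq\Id$ in $G$ and put $\varphi(\rho)=\|f\|_\rho$. The normal
subgroup $N_\varphi$ contains $f$, hence equals $G$, which we have just excluded.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo.main}]
Assertions 1 and 2 are false by Lemma~\ref{lem.proper}. Assertions 3 to 6 are
false by Corollary~\ref{cor.fail}, and so are $(P_\rho)$ and $(P_\rho^\diff)$ for
each individual $\rho$. All the stated equivalences follow.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%
\section{Two remarks}

\subsection*{An explicit bound}
Section~\ref{sec.fail} shows that if $\Phi_\tau$ is a product of $m$ elements of
$H$ of size $<2\pi$, then
$$
\tau\leq\tfrac{9\pi}{2}(m+3)(2m+3).
$$
So the number of factors needed for the $N$-th power of $\Phi_1$ grows at least
like $\sqrt N$, even when the whole plane is available.

\subsection*{What is not recovered}
Since we never convert a continuous fragmentation into a smooth one, we do not
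obtain the comparison between the continuous and smooth norms, nor the upper
bounds on these norms, found in \cite[sections~4 and~5]{LeRoux}. These estimates
are not part of Theorem~\ref{theo.main}.

\end{document}
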